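\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\I}{\mathcal I}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\St}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\allowdisplaybreaks[2]
\title{Global well-posedness for the attractive and repulsive\\
Lieb--Liniger gas with infinitely many particles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We construct the time evolution of the infinite Lieb--Liniger Bose gas on the line, for all times and for either sign of the coupling. The initial state needs only a finite energy density and, in the attractive case, a bound on its density fluctuations. The attractive gas is thermodynamically unstable, since $N$ particles can release an energy of order $N^3$. A many-body version of the net mass transfer argument of Athanassoulis shows that its kinetic energy nevertheless stays extensive at finite times. We combine this with a new locality estimate: information travels no faster than the square root of the total kinetic energy, whatever the coupling and the particle number. As a consequence, the quench from a Bose--Einstein condensate has a thermodynamic limit. Integrability is not used, and the proof covers bounded external potentials and gases with several components.

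\medskip\noindent\textbf{MSC 2020:} 82C10 (primary), 81V70, 35Q40, 35B45 (secondary).
\end{abstract}

\section{Introduction}

The Lieb--Liniger Hamiltonian \cite{LL},
\begin{equation}\label{eq:H}
 H=\sum_i\bigl(-\partial_i^2+U(x_i)\bigr)+c\sum_{i\ne l}\delta(x_i-x_l),\qquad c\in\R,
\end{equation}
describes bosons on a line with a contact interaction. It is the second quantization of the cubic Schr\"odinger equation, which is focusing for $c<0$. We allow any real $U\in L^\infty(\R)$. Much of the interest in \eqref{eq:H} concerns gases of positive density out of equilibrium, such as a condensate after a sudden change of the coupling \cite{DWBC,PCE}. These gases have infinitely many particles, so \eqref{eq:H} does not by itself define their evolution. For $c<0$ and $U=0$, the ground state energy of $N$ particles is $-c^2N(N^2-1)/12$ \cite{McGuire}, and conservation of energy does not exclude a collapse.

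A \emph{state} $\omega$ is a family of density matrices $\omega_I$ on the bosonic Fock spaces over $L^2(I)$, indexed by the bounded intervals $I$ and consistent under partial traces. We write $\|\omega-\omega'\|_L$ for the trace norm of $\omega_I-\omega'_I$ with $I=[-L,L]$. \emph{Local convergence} means convergence in each of these seminorms.

Finite systems live on $\X$, which is either $\R$ or a ring $[-\ell/2,\ell/2)$ of length $\ell\ge6$. For an $N$-particle wave function put
\[
 \N=N\|\Psi\|_2^2,\qquad \K=\sum_i\|\partial_i\Psi\|_2^2,\qquad
 \I=\sum_{i\ne l}\int_{x_i=x_l}|\Psi|^2,\qquad \langle f\rangle=\int f|\Psi|^2 .
\]
These quantities extend additively to density matrices on Fock space. Fix a density threshold $\kappa\ge1$. For a configuration $X=(x_1,\dots,x_N)$, put $n_X=\sum_i\one_{[x_i,x_i+1)}$ and define the \emph{transfer cost}
\begin{equation}\label{eq:D}
 D(X)=\inf\bigl\{\|F\|_2:\ F\in H^1(\X;\R),\ \ 0\le n_X-F'\le\kappa\bigr\},
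\end{equation}
with $\inf\emptyset=\infty$. Here $F$ is the net mass transfer that turns a density bounded by $\kappa$ into $n_X$. Set
\[
 \G=\N+\K+c\,\I\quad(c\ge0),\qquad\qquad \G=\N+\K+\langle D^2\rangle\quad(c<0).
\]
A \emph{finite state} is a density matrix $\rho$ on the Fock space over $\X$ with $\G(\rho)<\infty$. It evolves by $\rho_t=e^{-itH}\rho\,e^{itH}$. For $0<\gamma\le1$, our phase space is
\begin{equation}\label{eq:S}
 \St^\gamma=\{\omega:[\omega]_\gamma<\infty\},\qquad
 [\omega]_\gamma=\sup_{L\ge1}L^\gamma\inf_\rho\Bigl(\|\omega-\rho\|_L+L^{-1}\G(\rho)^{1/2}\Bigr),
\end{equation}
where $\rho$ runs over the finite states on the line. The infimum is modelled on the $K$-functional of interpolation theory. A finite energy density corresponds to $\gamma=1/2$; see Proposition~\ref{prop:data}.

\subsection{State of the art}

Constructing the dynamics of an infinite interacting quantum gas in the continuum is an old problem \cite[Section~6.3]{BR}, \cite{Sakai}. Lanford \cite{Lanford} solved its classical counterpart on the line for Lipschitz forces of finite range. Gebert et al.\ \cite{GNRS} and Hinrichs et al.\ \cite{HLS} construct the dynamics of fermions whose interaction is smeared at short distances. Buchholz \cite{Buchholz} and Siebert \cite{Siebert} obtain automorphisms of enlarged algebras by working at each fixed particle number. Recently, Lemm, Lu and Singh \cite{LLS} proved a Lieb--Robinson bound for one-dimensional continuum fermions.

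For bosons, the closest results are on the lattice. Kuwahara et al.\ \cite{KVS} and Deuchert et al.\ \cite{DLL} use moments of the local particle number to replace the Hamiltonian by one with bounded terms, to which the method of Lieb and Robinson \cite{LR} applies. In the continuum such a truncation also calls for high moments of the momentum. These are infinite for \eqref{eq:H}, because the contact condition produces a $p^{-4}$ tail \cite{OD}. The quench has been studied in detail by the Bethe ansatz \cite{DWBC,PCE}, but we know of no earlier proof that the dynamics of \eqref{eq:H} has a thermodynamic limit, for any $c\ne0$.

Our starting point is the paper of Athanassoulis \cite{A} on the focusing Gross--Pitaevskii equation with non-decaying data. The net mass transfer function, the mass-weighted cancellation and the Gronwall argument built on them are taken from there.

\subsection{Main result and the idea behind it}

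Put $c_-=\max(-c,0)$ and $\Theta(t)=(1+|t|)\,e^{44c_-\kappa|t|}$.

\begin{theorem}[The infinite Lieb--Liniger gas]\label{thm:main}
Let $c\in\R$, $U\in L^\infty(\R;\R)$, $\kappa\ge1$ and $0<\gamma\le1$. There is a one-parameter group of maps $\omega\mapsto\omega_t$ of $\St^\gamma$ with the following properties. The constant $C$ depends only on $c,\|U\|_\infty,\kappa,\gamma$.

\smallskip\noindent\textup{(i) Thermodynamic limit.} For $L\ge1$ and every finite state $\rho$, on the line or on a ring of length $\ell>4L$,
\begin{equation}\label{eq:limit}
 \|\omega_t-\rho_t\|_L\le\|\omega-\rho\|_{2L}
 +C\Theta(t)\bigl([\omega]_\gamma L^{-\gamma}+L^{-1}\G(\rho)^{1/2}\bigr).
\end{equation}

\noindent\textup{(ii) Growth.} The path $t\mapsto\omega_t$ is continuous for local convergence, and $[\omega_t]_\gamma\le C\Theta(t)[\omega]_\gamma$.

\smallskip\noindent\textup{(iii) Dependence on the data.} For $\omega,\omega'\in\St^\gamma$ and $L\ge1$,
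\begin{equation}\label{eq:dependence}
 \|\omega_t-\omega'_t\|_L\le\|\omega-\omega'\|_{2L}
 +C\Theta(t)\bigl([\omega]_\gamma+[\omega']_\gamma\bigr)L^{-\gamma}.
\end{equation}

\noindent\textup{(iv) Uniqueness.} For each $t$, this is the only map that extends the evolution of finite states on the line and is continuous, for local convergence, on the sets $\{[\omega]_\gamma\le A\}$.
\end{theorem}

Estimate \eqref{eq:dependence} is a bound of Lieb--Robinson type. For $c\ge0$ and $\gamma=1/2$, it confines the effect of a perturbation to distances of order $t^2$. The theorem concerns states; we make no claim about automorphisms of a $C^*$-algebra.

\begin{remark}[Idea of the proof: the kinetic energy limits the speed of information]
Let $\psi$ be a one-particle solution. Let $v$ solve the same equation on the shrinking half-line $x>Vt$, with the same data there and a Neumann condition at $x=Vt$. Then $u=\psi-v$ satisfies
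\[
 \frac{d}{dt}\int_{Vt}^\infty|u|^2\,dx=\Bigl[-V|u|^2+2\operatorname{Im}(\bar u\psi_x)\Bigr]_{x=Vt}
 \le V^{-1}|\psi_x(t,Vt)|^2 .
\]
The moving boundary absorbs particles, as in \cite{Tumulka}, and the absorption pays for the wrong boundary condition. A contact interaction does not act across the boundary. Lemma~\ref{lem:speed} turns this into a many-body statement: data at distance $R$ have an effect of order at most $|t|\sqrt{\K}/R$. The limit therefore exists if the kinetic energy of a system of size $L$ stays well below $L^2$.

For $c<0$, conservation of energy only gives $\K\lesssim L^3$. However, a cluster of $m$ particles has transfer cost $D^2\gtrsim m^3$, which is the order of its binding energy. The mass-weighted cancellation gives both
\[
 \K(t)\lesssim\G(0)+\langle D^2\rangle_t
 \qquad\text{and}\qquad
 \Bigl|\frac{d}{dt}\langle D^2\rangle_t^{1/2}\Bigr|\lesssim\K(t)^{1/2}.
\]
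This system is linear, as in \cite{A}, and yields $\K(t)\lesssim e^{C|t|}L$. In \cite{A} the transfer is measured from the initial density. Positions at two different times cannot be observed jointly, so in \eqref{eq:D} we measure it from the best bounded density instead.
\end{remark}

\subsection{Application to quenches and to other gases}

Let $\mathcal E_L(\omega)$ be the value of $\N+\K+\I$ in $\omega_{[-L,L]}$, with derivatives taken inside the interval. Let $N_I$ be the number of particles in $I$.

\begin{proposition}[Admissible data]\label{prop:data}
Let $0<\gamma\le1/2$ and suppose that $\mathcal E_L(\omega)=O(L^{2-2\gamma})$. If $c<0$, suppose also that
\begin{equation}\label{eq:density}
 \sup_{|I|\ge1}\ \omega\bigl((N_I-\tfrac\kappa4|I|)_+^4\bigr)<\infty .
\end{equation}
Then $\omega\in\St^\gamma$. In particular, $\St^{1/2}$ contains the coherent state of every $u\in L^\infty$ with $\int_{-L}^L|u'|^2=O(L)$, provided that $\kappa\ge8\|u\|_\infty^2$.
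\end{proposition}

This includes the coherent states of all the Zhidkov data of \cite{A}. The exponent $2$ cannot be reached, even for $c=0$; see Remark~\ref{rem:sharp}.

\begin{proposition}[Quench from a condensate]\label{prop:quench}
Fix $\varrho>0$ and $\kappa=\max(1,8\varrho)$. Let $\rho^N$ be the state of $N$ particles with constant wave function on the ring of length $\ell=N/\varrho$. Let $\omega$ be the phase average of the coherent state of the constant $\sqrt\varrho$. Then, for $\ell>256$ and all $t$,
\[
 \|\rho^N_t-\omega_t\|_{\ell^{3/4}}\le C\Theta(t)\,\ell^{-1/4},
\]
where $C$ also depends on $\varrho$. If $U=0$ and $c<0$, then $\omega_t(N_I^3)\le Ce^{88|c|\kappa|t|}$ for every unit interval $I$.
\end{proposition}

\begin{proposition}[Several components]\label{prop:components}
Consider bosons or fermions with $r$ internal states and the interaction $\sum_{i\ne l}\delta(x_i-x_l)\mathsf C_{il}$. Here $\mathsf C\ne0$ is a Hermitian matrix on $\mathbb C^r\otimes\mathbb C^r$ that commutes with the exchange of the factors. Fermionic states are assumed even. Then Theorem~\ref{thm:main} holds with $\G=\N+\K+\langle D^2\rangle$ and with $\|\mathsf C\|$ in place of $c_-$.
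\end{proposition}

\section{Functional framework}

We record three facts about a fixed number $N$ of particles. Let $m_i$ be the number of indices $l$ with $|x_l-x_i|<1$, and put $\M=\langle\sum_im_i^2\rangle$. On a ring, differences are taken modulo $\ell$.

\begin{lemma}[The contact term]\label{lem:contact}
For $\Psi\in H^1(\X^N)$,
\begin{equation}\label{eq:contact}
 |c|\,\I\le\tfrac12\K+c^2\M+\N .
\end{equation}
\end{lemma}
\begin{proof}
The function $\varphi(x)=\frac12\operatorname{sgn}(x)(1-|x|)_+$ satisfies $\delta=\varphi'+\frac12\one_{(-1,1)}$. Hence, for $\Phi,\Psi\in H^1$,
\begin{equation}\label{eq:trace}
 \int_{x_i=x_l}\bar\Phi\Psi=-\int\varphi(x_i-x_l)\,\partial_i(\bar\Phi\Psi)
 +\frac12\int\one_{\{|x_i-x_l|<1\}}\bar\Phi\Psi .
\end{equation}
Take $\Phi=\Psi$ and sum over $i\ne l$. Since $\sum_l|\varphi(x_i-x_l)|\le m_i/2$, Cauchy--Schwarz gives $\I\le\M^{1/2}(\K^{1/2}+\frac12\N^{1/2})$. Young's inequality gives \eqref{eq:contact}.
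\end{proof}

As $\M\le N^3\|\Psi\|_2^2$, the form \eqref{eq:H} is closed and bounded below on $H^1(\X^N)$. This defines $H$ in each sector. For $\Psi\in H^1$, the solution $\Psi_t=e^{-itH}\Psi$ lies in $C(\R;H^1)\cap C^1(\R;H^{-1})$ and conserves the energy.

\begin{lemma}[Continuity equation]\label{lem:continuity}
If $\Psi\in H^1$ and $f$ is real, bounded and Lipschitz on $\X^N$, then
\[
 \frac{d}{dt}\langle f\rangle_t=2\operatorname{Im}\int\overline{\Psi_t}\,\nabla f\cdot\nabla\Psi_t .
\]
\end{lemma}
\begin{proof}
Test the equation against $f\Psi_t\in H^1$ and take imaginary parts. The terms containing $U$ and $\delta$ are real and drop out.
\end{proof}

Divide $\X$ into cells $[jh,(j+1)h)$, with $\ell/h$ an even integer on a ring. Let $\Pi^h$ be the projection on functions that are constant on products of cells. Let $a_j$ annihilate the normalized indicator of the $j$th cell, and let $U_j$ be the mean of $U$ on that cell. The Bose--Hubbard approximation of $H$ is
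\begin{gather*}
 H^h=\K^h+\sum_jU_ja_j^*a_j+c\,\I^h,\\
 \K^h=h^{-2}\sum_j(a_{j+1}-a_j)^*(a_{j+1}-a_j),\qquad
 \I^h=h^{-1}\sum_ja_j^{*2}a_j^2 .
\end{gather*}
We use the symbols $\K^h,\I^h$ for the expectations of these operators too.

\begin{lemma}[Lattice approximation]\label{lem:lattice}
Let $\Psi\in H^1(\X^N)$ and $\Psi^h_t=e^{-itH^h}\Pi^h\Psi$. Then $\K^h(\Psi^h_t)$ and $\I^h(\Psi^h_t)$ are bounded uniformly in $t$ and $h\le1$. For each $t$, as $h\to0$, we have $\Psi^h_t\to\Psi_t$ in $L^2$ and $\K^h(\Psi^h_t)\to\K(\Psi_t)$.
\end{lemma}
\begin{proof}
Let $T_i$ be the translation by $h$ in $x_i$, and $\nabla_i^h=(T_i-1)/h$. Then $\K^h=\sum_i\|\nabla^h_i\Psi\|_2^2$. The operator $\I^h$ is multiplication by $h^{-1}\sum_{i\ne l}\one_{\{k_{il}=0\}}$, where $k_{il}$ is the difference of the cell indices of $x_i$ and $x_l$. Put $\varphi^h=\varphi(h(k_{il}+\frac12))$. Summation by parts gives, for $\Phi,\Psi\in L^2$,
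\begin{equation}\label{eq:discrete-trace}
 h^{-1}\int_{k_{il}=0}\bar\Phi\Psi
 =-\int\varphi^h\bigl(\overline{\nabla_i^h\Phi}\,\Psi+\overline{T_i\Phi}\,\nabla_i^h\Psi\bigr)+\int\psi^h\bar\Phi\Psi .
\end{equation}
Here $\varphi^h$ and $\psi^h$ converge boundedly almost everywhere to the two coefficients in \eqref{eq:trace}. In particular $\I^h\le C_N(\|\Psi\|_2\sqrt{\K^h}+\|\Psi\|_2^2)$. Since $\nabla_i^h\Pi^h\Psi\to\partial_i\Psi$ in $L^2$, the initial energies converge. Conservation of the lattice energy gives the uniform bounds.

For $\Phi\in H^1$, the functions $t\mapsto\langle\Phi,\Psi_t^h\rangle$ are now uniformly Lipschitz. Along a subsequence, $\Psi^h_t\rightharpoonup\Psi^*_t$ and $\nabla^h_i\Psi^h_t\rightharpoonup\partial_i\Psi^*_t$ for every $t$. By \eqref{eq:discrete-trace} and \eqref{eq:trace}, $\Psi^*$ is a weak solution for $H$, bounded in $H^1$, with datum $\Psi$. Applying bounded spectral projections of $H$ shows that $\Psi^*_t=\Psi_t$. Thus the whole family converges weakly. The $L^2$ norms converge, so it converges strongly. By \eqref{eq:discrete-trace}, the potential and contact energies then converge at time $t$. Conservation of energy gives the convergence of $\K^h$.
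\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We begin with the locality estimate, which does not depend on $c$, $U$ or the number of particles. Its proof uses the one-way coupling of open quantum systems introduced by Gardiner \cite{Gardiner} and Carmichael \cite{Carmichael}.

\begin{lemma}[Speed of information]\label{lem:speed}
Let $L,R>0$ and $t>0$. Let $\rho$ be a finite state on the line. Let $\rho'$ be a finite state on the line or on a ring of length $\ell>2(L+R)$. Then
\begin{equation}\label{eq:speed}
 \|\rho_t-\rho'_t\|_L\le\|\rho-\rho'\|_{L+R}
 +\frac{24}{R}\left(t\int_0^t\bigl[\K(\rho_s)+\K(\rho'_s)\bigr]\,ds\right)^{1/2}.
\end{equation}
The analogous bound holds backward in time.
\end{lemma}
\begin{proof}
Keep finitely many eigenvectors of each state, and project them on the sectors with at most $N$ particles. The resulting positive operators approximate the states in trace norm, and have smaller kinetic energy at all times. It suffices to prove \eqref{eq:speed} for them. Each is the partial trace of a vector of norm at most one, in the truncated Fock space tensored with an auxiliary space on which nothing acts.

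We work on a lattice of small spacing $h$, where all the operators below are bounded. Let $\Psi_s$ denote the lattice evolution of one of the two vectors, started as in Lemma~\ref{lem:lattice}.

\smallskip\noindent\textup{(i) The moving cut.}
Put $j_0=\lceil L/h\rceil$ and $M=\lfloor R/(3h)\rfloor$, and fix $m\in\{M,\dots,2M-1\}$. Divide $[0,t]$ into $M$ stages of length $t/M$. Initially the \emph{interior} consists of the sites $|j|\le j_0+m$, whose cells lie in $[-L-R,L+R]$. During stage $k=0,\dots,M-1$, the two sites $\pm(j_0+m-k)$ are handed over to the exterior. The final interior still covers $[-L,L]$.

We write the formulas for one such site $j$; the terms for the other site are added in the same way. Let $a_{\rm in}$ and $a_{\rm out}$ be the modes of its inner and outer neighbours. Replace $a_j$ by two modes, $\alpha$ in the interior and $\beta$ in the exterior. Fix a small $\sigma>0$. Let $\chi,\eta>0$ satisfy $\chi^2+\eta^2=1$, with $\chi^2$ decreasing from $1-\sigma$ to $\sigma$ during the stage at the constant rate $\lambda=(1-2\sigma)M/t$. Define
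\[
 a=\chi\alpha+\eta\beta,\qquad b=\eta\alpha-\chi\beta,\qquad
 P=\frac\alpha\chi,\qquad Q=\frac\beta\eta,\qquad B=P-Q=\frac b{\chi\eta}.
\]
The modes $a,b$ are orthonormal, and
\begin{equation}\label{eq:algebra}
 P=a+\eta^2B,\qquad Q=a-\chi^2B,\qquad \alpha^2+\beta^2=a^2+b^2 .
\end{equation}
Let $J=J(s)$ be the isometry that identifies $a_j$ with $a$ and leaves $b$ empty. Then $BJ=0$ and $PJ=QJ=aJ=Ja_j$. Since $\dot a=-\frac\lambda2B$,
\begin{equation}\label{eq:Jdot}
 \dot J=\dot a^*aJ=-\tfrac\lambda2B^*aJ .
\end{equation}

Define $\widetilde H$ from $H^h$ by four substitutions. Replace $a_j$ by $P$ in the inner bond and by $Q$ in the outer bond. Replace $a_j^*a_j$ by $\alpha^*\alpha+\beta^*\beta$ in the potential term, and $a_j^{*2}a_j^2$ by $\alpha^{*2}P^2+\beta^{*2}Q^2$ in the interaction. Then $\widetilde H=H_{\rm int}+H_{\rm ext}$ is the sum of a self-adjoint interior operator and a self-adjoint exterior operator. By \eqref{eq:algebra},
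\begin{gather*}
 (\widetilde HJ-JH^h)\Psi_s=B^*Z,\\
 Z=h^{-2}J\bigl[\eta^2(a_j-a_{\rm in})-\chi^2(a_j-a_{\rm out})\bigr]\Psi_s
 +ch^{-1}\chi\eta\,b^*Ja_j^2\Psi_s .
\end{gather*}
The mode $b$ is empty in the first term and singly occupied in the second. The two terms are therefore orthogonal, and
\begin{equation}\label{eq:Z}
 \|Z\|^2\le e_j(s):=h^{-4}\sum_\pm\|(a_{j\pm1}-a_j)\Psi_s\|^2+c^2h^{-2}\|a_j^2\Psi_s\|^2 .
\end{equation}

\smallskip\noindent\textup{(ii) An evolution with an autonomous interior.}
Put
\[
 G=-i\widetilde H-\tfrac\lambda2\bigl(P^*P+Q^*Q-2Q^*P\bigr),\qquad\text{so that}\qquad G+G^*=-\lambda B^*B .
\]
Define a density operator $\tilde\rho$, starting from $|\Psi_0\rangle\langle\Psi_0|$, as follows. At the beginning of each stage, conjugate by $J$. During the stage, solve the Lindblad equation
\[
 \partial_s\tilde\rho=G\tilde\rho+\tilde\rho G^*+\lambda B\tilde\rho B^* .
\]
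At the end of the stage, trace out $\alpha$ and rename $\beta$ as $a_j$. Each operation is completely positive and preserves the trace.

An interior observable $A$ commutes with $Q$, $Q^*$ and $H_{\rm ext}$. Expanding the products gives
\begin{equation}\label{eq:cascade}
 G^*A+AG+\lambda B^*AB=i[H_{\rm int},A]+\lambda\bigl(P^*AP-\tfrac12P^*PA-\tfrac12AP^*P\bigr).
\end{equation}
Hence the interior marginal solves a closed Lindblad equation. The operations at the two ends of a stage also act on this marginal alone. Thus the final interior marginal is the image of the initial one under a quantum channel. This channel is the same for the two systems, and it does not increase trace distances.

\smallskip\noindent\textup{(iii) Comparison with the true evolution.}
Define a vector $\Phi$, starting from $\Psi_0$, by keeping one branch of each operation. Apply $J$ at the beginning of each stage, solve $\dot\Phi=G\Phi$ during it, and project on the vacuum of $\alpha$ at its end. The omitted terms in the Dyson series and in the partial trace are positive. Hence $\tilde\rho\ge|\Phi\rangle\langle\Phi|$ at all times.

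By \eqref{eq:Jdot}, $GJ=-i\widetilde HJ+\dot J$. Therefore $u=J\Psi_s-\Phi$ solves $\dot u=Gu+iB^*Z$ during a stage, and
\begin{equation}\label{eq:absorb}
 \frac{d}{ds}\|u\|^2\le-\lambda\|Bu\|^2+2\|Bu\|\,\|Z\|\le\lambda^{-1}e_j(s).
\end{equation}
At the end of the stage, the projection is a contraction and maps $J\Psi_s$ to $(1-\sigma)^{a_j^*a_j/2}\Psi_s$. This vector is within $N\sigma$ of $\Psi_s$. Let $j_\pm(s)$ be the two sites being handed over at time $s$. Accumulating \eqref{eq:absorb} over all stages gives
\[
 \|\Psi_t-\Phi_t\|\le\Bigl(\frac{E_m}{1-2\sigma}\Bigr)^{1/2}+2MN\sigma,\qquad
 E_m=\frac tM\int_0^t\bigl[e_{j_+(s)}(s)+e_{j_-(s)}(s)\bigr]\,ds .
\]
The positive operator $\tilde\rho_t-|\Phi_t\rangle\langle\Phi_t|$ has trace $\|\Psi_t\|^2-\|\Phi_t\|^2\le2\|\Psi_t-\Phi_t\|$. Hence the trace distance from $\tilde\rho_t$ to $|\Psi_t\rangle\langle\Psi_t|$ is at most $4\|\Psi_t-\Phi_t\|$.

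Apply this to both systems, use part (ii), and let $\sigma\to0$. With $\rho^h,\rho'^h$ denoting the lattice states, we obtain
\begin{equation}\label{eq:lattice-speed}
 \|\rho^h_t-\rho'^h_t\|_L\le\|\rho^h_0-\rho'^h_0\|_{L+R}+4\sqrt2\,(E_m+E'_m)^{1/2}.
\end{equation}

\smallskip\noindent\textup{(iv) Averaging over the cut.}
At a fixed time, the sites $j_\pm(s)$ are distinct as $m$ varies. Also $\sum_je_j=2h^{-2}\K^h+c^2h^{-1}\I^h$. By Lemma~\ref{lem:lattice},
\[
 \frac1M\sum_mE_m\le\frac t{(Mh)^2}\int_0^t\bigl(2\K^h+c^2h\,\I^h\bigr)\,ds
 \ \longrightarrow\ \frac{18\,t}{R^2}\int_0^t\K\,ds\qquad(h\to0).
\]
Choose the $m$ that minimizes $E_m+E'_m$, and let $h\to0$ in \eqref{eq:lattice-speed}. This gives \eqref{eq:speed}. For negative times, repeat the argument with $-H^h$.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Theorem~\ref{thm:main}]
Steps 1 and 2 bound the kinetic energy of finite systems by the net mass transfer method. Step~3 takes the thermodynamic limit. Step~4 proves the estimates, and Step~5 the group law and uniqueness.

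\medskip\noindent\textbf{Step 1. The transfer cost and the mass-weighted cancellation.}
Fix $N$, with $N\le\kappa\ell$ on a ring; for larger $N$ we have $D=\infty$. Call $F$ admissible for $X$ if it satisfies the constraints in \eqref{eq:D}, and write $\nu=n_X-F'$. One admissible function is the queue length
\begin{equation}\label{eq:queue}
 F_X(x)=\sup_{y\ge0}\Bigl(\int_{x-y}^xn_X-\kappa y\Bigr),
\end{equation}
where $n_X$ is extended periodically on a ring. Indeed, $F_X$ is a primitive of $n_X-\kappa$ minus its running infimum, and this infimum has slope in $[-\kappa,0]$. Moreover $0\le F_X\le N$, and $\nu=\kappa$ where $F_X>0$. Since $\int\nu=N$, we get $D^2\le N^3/\kappa$.

For every admissible $F$ we have $\int F'F^2=0$. This is the cancellation of \cite{A}, and it gives
\begin{equation}\label{eq:cancellation}
 \int n_XF^2=\int\nu F^2\le\kappa\|F\|_2^2 .
\end{equation}
We draw two consequences. The first is
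\begin{equation}\label{eq:lipschitz}
 |D(X)-D(X')|\le\sqrt\kappa\,|X-X'|,
\end{equation}
with the Euclidean distance on $\X^N$. Let $X(s)=X+sv$, and let $F$ be admissible for $X$. Put
\[
 \mathsf j_s=\sum_iv_i\one_{[x_i(s),x_i(s)+1)},\qquad F_s=F-\int_0^s\mathsf j_{s'}\,ds' .
\]
Since $\partial_sn_{X(s)}=-\partial_x\mathsf j_s$, the function $F_s$ is admissible for $X(s)$, with the same $\nu$. By Cauchy--Schwarz and \eqref{eq:cancellation},
\[
 \frac12\Bigl|\frac d{ds}\|F_s\|_2^2\Bigr|=\Bigl|\int F_s\,\mathsf j_s\Bigr|
 \le|v|\Bigl(\int n_{X(s)}F_s^2\Bigr)^{1/2}\le\sqrt\kappa\,|v|\,\|F_s\|_2 .
\]
Thus $\|F_1\|_2\le\|F\|_2+\sqrt\kappa|v|$, and \eqref{eq:lipschitz} follows. This is an analogue of the Benamou--Brenier bound for the Wasserstein distance \cite{BB}.

The second consequence is
\begin{equation}\label{eq:clusters}
 \sum_im_i^2\le240\,\kappa D(X)^2+200\,\kappa^2N .
\end{equation}
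Let $p(x)$ be the number of particles in $[x-2,x+2]$. An admissible $F$ satisfies $F(x+3)-F(x-2)\ge p(x)-5\kappa$. Use $n_X\ge F'$, $n_X\ge0$, and the inequality $b^3-a^3\ge(b-a)^3/4$ for $b\ge a$. They give
\[
 \int_{x-2}^{x+3}n_XF^2\ge\tfrac1{12}\bigl(p(x)-5\kappa\bigr)_+^3 .
\]
Integrating in $x$ and using \eqref{eq:cancellation}, we get $\int(p-5\kappa)_+^3\le60\kappa D^2$. Next, $m_i\le p(x)$ when $|x-x_i|\le1$, so $\sum_im_i^2\le\frac12\int p^3$. Finally, $p^3\le8(p-5\kappa)_+^3+100\kappa^2p$ and $\int p=4N$. This proves \eqref{eq:clusters}.

\medskip\noindent\textbf{Step 2. The kinetic energy stays extensive.}
We claim that every finite state satisfies
\begin{equation}\label{eq:apriori}
 \G(\rho_t)^{1/2}\le Ce^{44c_-\kappa|t|}\,\G(\rho)^{1/2},
\end{equation}
with $C$ independent of $\X$ and of the number of particles. By additivity it suffices to treat one $N$-particle wave function. For $c\ge0$, conservation of energy gives $\G(t)\le(1+2\|U\|_\infty)\G(0)$.

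Let $c<0$ and put $y(t)=\langle D^2\rangle_t^{1/2}$. Conservation of energy, \eqref{eq:contact} and \eqref{eq:clusters} give
\[
 \K(t)\le\K(0)+2\|U\|_\infty\N+|c|\,\I(t)\le C\G(0)+\tfrac12\K(t)+240\,c^2\kappa\,y(t)^2 .
\]
Since $\sqrt{480}<22$, it follows that
\begin{equation}\label{eq:kinetic}
 \K(t)^{1/2}\le C\G(0)^{1/2}+22|c|\sqrt\kappa\,y(t).
\end{equation}
By Step~1, $D^2$ is bounded and Lipschitz, with $|\nabla D^2|\le2\sqrt\kappa D$. Lemma~\ref{lem:continuity} gives $|(y^2)'|\le4\sqrt\kappa\,y\,\K^{1/2}$. Hence, almost everywhere,
\[
 |y'|\le2\sqrt\kappa\,\K^{1/2}\le C\G(0)^{1/2}+44|c|\kappa\,y .
\]
Gronwall's inequality bounds $y$, and \eqref{eq:kinetic} then bounds $\K$. This proves \eqref{eq:apriori}.

\medskip\noindent\textbf{Step 3. The thermodynamic limit.}
Lemma~\ref{lem:speed} with $R=L$, together with \eqref{eq:apriori}, gives
\begin{equation}\label{eq:two-states}
 \|\rho_t-\rho'_t\|_L\le\|\rho-\rho'\|_{2L}+C\Theta(t)L^{-1}\bigl(\G(\rho)^{1/2}+\G(\rho')^{1/2}\bigr).
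\end{equation}
Let $\omega\in\St^\gamma$, $A>[\omega]_\gamma$ and $L\ge1$. Put $L_k=2^kL$. For $k\ge1$, choose finite states $\rho^k$ on the line with
\begin{equation}\label{eq:approximants}
 \|\omega-\rho^k\|_{L_k}+L_k^{-1}\G(\rho^k)^{1/2}\le AL_k^{-\gamma}.
\end{equation}
By \eqref{eq:two-states}, $\|\rho^k_t-\rho^{k+1}_t\|_{L_{k-1}}\le C\Theta(t)AL_k^{-\gamma}$. These bounds are summable. Hence the restrictions of $\rho^k_t$ to each bounded interval converge in trace norm, locally uniformly in $t$. The limits form a state $\omega_t$, which depends continuously on $t$, and
\begin{equation}\label{eq:rate}
 \|\omega_t-\rho^k_t\|_{L_{k-1}}\le C\Theta(t)AL_k^{-\gamma}.
\end{equation}
The limit does not depend on $A$, $L$ or the choice of the $\rho^k$. Indeed, given two such sequences, apply \eqref{eq:two-states} to pairs of terms whose scales differ by a factor of at most two.

\medskip\noindent\textbf{Step 4. Growth and dependence on the data.}
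Apply \eqref{eq:two-states} to $\rho^1$ and $\rho$, and use \eqref{eq:approximants} and \eqref{eq:rate}. Letting $A\downarrow[\omega]_\gamma$ gives \eqref{eq:limit}. Next, \eqref{eq:rate} and \eqref{eq:apriori} give
\[
 \|\omega_t-\rho^1_t\|_L+L^{-1}\G(\rho^1_t)^{1/2}\le C\Theta(t)AL^{-\gamma}.
\]
Since $L\ge1$ is arbitrary, this proves (ii). For (iii), use \eqref{eq:limit} with $\rho$ equal to the first approximant of $\omega'$, and then \eqref{eq:rate} for $\omega'$.

\medskip\noindent\textbf{Step 5. Group law and uniqueness.}
Apply \eqref{eq:limit} to the state $\omega_t$ and the finite state $\rho^k_t$, at time $s$ and scale $L_{k-2}$. The right-hand side tends to zero as $k\to\infty$, by \eqref{eq:rate} and \eqref{eq:apriori}. Thus $\rho^k_{t+s}$ converges locally to $(\omega_t)_s$, and $(\omega_t)_s=\omega_{t+s}$.

A finite state $\rho$ on the line has $[\rho]_\gamma\le\G(\rho)^{1/2}$. Taking $\omega=\rho$ and $L\to\infty$ in \eqref{eq:limit} shows that the flow extends the evolution of finite states. It is continuous on bounded sets by \eqref{eq:dependence}.

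Finally, $[\rho^k]_\gamma\le2A$. At scales above $L_k$, use $\rho^k$ itself as the competitor in \eqref{eq:S}. At smaller scales, use the competitors of $\omega$ and \eqref{eq:approximants}. Thus $\omega$ is the local limit of a bounded sequence of finite states, and any continuous extension must send it to $\lim_k\rho_t^k=\omega_t$.
\end{proof}

\section{Extending the method to random data and several components}

The first lemma bounds the transfer cost of an initial state by its density fluctuations. The second extends the two main estimates to matrix interactions.

\begin{lemma}[Transfer for random configurations]\label{lem:random}
Let $X$ be a random finite configuration such that $\mathbb E(N_I-\frac\kappa4|I|)_+^4\le A$ for all intervals with $|I|\ge1$. On a ring, assume $N\le\kappa\ell$ and count particles in the periodic extension. Then $\sup_x\mathbb EF_X(x)^3\le C_{\kappa,A}$. Consequently $\mathbb ED^2\le C_{\kappa,A}\,\ell$ on a ring, and $\mathbb ED^2\le C_{\kappa,A}\,L$ on the line if $X\subset[-2L,2L]$ and $L\ge1$.
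\end{lemma}
\begin{proof}
Put $I_k=[x-2^k,x]$. Given $y\ge0$, let $k\ge0$ be minimal with $y+1\le2^k$. Then $\int_{x-y}^xn_X\le N_{I_k}$ and $y\ge2^{k-1}-1$. By \eqref{eq:queue},
\[
 F_X(x)\le\kappa+\sup_{k\ge0}\bigl(N_{I_k}-\tfrac\kappa2|I_k|\bigr)_+ .
\]
Moreover
\[
 \bigl(N_{I_k}-\tfrac\kappa2|I_k|\bigr)_+^3\le\frac4{\kappa2^k}\bigl(N_{I_k}-\tfrac\kappa4|I_k|\bigr)_+^4 .
\]
Summing over $k$ gives the first assertion, and $D\le\|F_X\|_2$ gives the bound on a ring. On the line, $F_X$ vanishes to the left of $-2L$. To the right of $2L+1$ it decreases with slope $-\kappa$ until it reaches zero. Hence
\[
 \|F_X\|_2^2=\int_{-2L}^{2L+1}F_X^2+\frac{F_X(2L+1)^3}{3\kappa},
\]
whose expectation is $O(L)$.
\end{proof}

\begin{lemma}[Matrix interactions]\label{lem:matrix}
In the setting of Proposition~\ref{prop:components}, estimate \eqref{eq:speed} holds unchanged, and \eqref{eq:apriori} holds with $\|\mathsf C\|$ in place of $c_-$.
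\end{lemma}
\begin{proof}
Wave functions now take values in $(\mathbb C^r)^{\otimes N}$. The interaction energy is real and bounded in modulus by $\|\mathsf C\|\,\I$. Identities \eqref{eq:trace} and \eqref{eq:discrete-trace} hold with $\mathsf C_{il}$ inserted. Thus Lemmas~\ref{lem:contact}--\ref{lem:lattice} keep their proofs. In Step~2 the energy balance has the additional term $\|\mathsf C\|\,\I(0)$. It is at most $C\G(0)$ by \eqref{eq:contact} and \eqref{eq:clusters}, so \eqref{eq:apriori} follows as before.

In Lemma~\ref{lem:speed}, split every component $a_{j\mu}$ of the mode $a_j$, and sum the terms containing $P,Q,B$ over $\mu$. The split interaction is $\chi^{-2}$ times the on-site interaction of the $\alpha_\mu$, plus $\eta^{-2}$ times that of the $\beta_\mu$. For both statistics,
\[
 \alpha_\mu\alpha_{\mu'}+\beta_\mu\beta_{\mu'}=a_\mu a_{\mu'}+b_\mu b_{\mu'} .
\]
The interaction therefore contributes to $(\widetilde HJ-JH^h)\Psi_s$ only terms of the form $b_\mu^*b_{\mu'}^*Ja_{j\nu}a_{j\nu'}\Psi_s$, with coefficients $O(h^{-1})$. So the remainder is $\sum_\mu B_\mu^*Z_\mu$. The sum $\sum_\mu\|Z_\mu\|^2$ obeys \eqref{eq:Z}, summed over components and with another constant in place of $c^2$. That term again disappears in part (iv).

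For fermions, all the operations preserve evenness, so trace distances are attained on even observables. An even interior observable commutes with $Q_\mu$, $Q_\mu^*$ and $H_{\rm ext}$. Hence \eqref{eq:cascade} holds for it, and the right-hand side is again even. The rest of the proof is unchanged.
\end{proof}

\section{Proofs of Propositions~\ref{prop:data}--\ref{prop:components}}

\begin{proof}[\normalfont\bfseries Proof of Proposition~\ref{prop:data}]
Let $\zeta$ equal $1$ on $[-L,L]$, vanish outside $[-2L,2L]$, and be linear in between. Apply to $\omega_{[-2L,2L]}$ the second quantization of the isometry $f\mapsto(\zeta f,\sqrt{1-\zeta^2}f)$, and trace out the second factor. This is the standard localization in Fock space \cite{Lewin}. The resulting state $\rho$ agrees with $\omega$ on $[-L,L]$. Its $k$-particle density matrix is that of $\omega$, multiplied on both sides by $\zeta^{\otimes k}$. Its position distribution is obtained by keeping each particle independently with probability $\zeta(x)^2$.

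It follows that $(\N+\K+\I)(\rho)\le3\,\mathcal E_{2L}(\omega)$. Deleting particles preserves \eqref{eq:density}, so for $c<0$ Lemma~\ref{lem:random} gives $\langle D^2\rangle_\rho=O(L)$. In both cases $\G(\rho)=O(L^{2-2\gamma})$. Hence $\omega\in\St^\gamma$.

For the coherent state of $u$, we have $\mathcal E_L=\int_{-L}^L(|u|^2+|u'|^2+|u|^4)=O(L)$. The variable $N_I$ is Poisson with mean at most $\kappa|I|/8$, and the Chernoff bound gives \eqref{eq:density}.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Proposition~\ref{prop:quench}]
The state $\omega$ has the same local energy and number distribution as the coherent state. Thus $\omega\in\St^{1/2}$ by Proposition~\ref{prop:data}. In $\rho^N$ we have $\K=0$ and $\I=N(N-1)/\ell$, and the positions are independent and uniform. The Chernoff bound and Lemma~\ref{lem:random} give $\G(\rho^N)\le C\ell$.

On $I=[-2L,2L]$, both states are mixtures of the constant $k$-particle wave functions. The weights are Poisson for $\omega$ and binomial for $\rho^N$, with the same mean. The total variation distance between $\mathrm{Bin}(N,p)$ and $\mathrm{Poisson}(Np)$ is at most $p$ \cite{BH}. Hence $\|\omega-\rho^N\|_{2L}\le8L/\ell$. Now \eqref{eq:limit} with $\gamma=1/2$ and $L=\ell^{3/4}$ gives the first assertion.

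For the second, observe that $\int N_{[x,x+1)}^3\,dx\le\sum_im_i^2$. When $U=0$, the state $\rho^N_t$ is translation invariant. Thus \eqref{eq:clusters} and \eqref{eq:apriori} give $\rho^N_t(N_I^3)\le Ce^{88|c|\kappa|t|}$ for unit intervals $I$. The bound passes to the limit by Fatou's lemma.
\end{proof}

\begin{proof}[\normalfont\bfseries Proof of Proposition~\ref{prop:components}]
Steps 3--5 of the proof of Theorem~\ref{thm:main} use only \eqref{eq:speed} and \eqref{eq:apriori}. Lemma~\ref{lem:matrix} provides both.
\end{proof}

\begin{remark}[Quadratic growth of the energy is too fast]\label{rem:sharp}
Let $c=0$ and $U=0$, and fix a nonzero $g\in C_c^\infty(-1,1)$. The coherent state of the bounded function
\[
 u(x)=\sum_{k\ge2}e^{-i2^{k-1}x}g(x-2^k)
\]
has $\mathcal E_L=O(L^2)$. At time $1$, the partial sum over $k\le m$ has evolved into
\[
 g_1(x)\sum_{2\le k\le m}e^{i\theta_k}e^{-i2^{k-1}x},\qquad g_1=e^{i\partial_x^2}g,
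\]
for some phases $\theta_k$. Its mass on $[-1,1]$ is $m\int_{-1}^1|g_1|^2+O(1)$, because the cross terms are $O(2^{-\max(k,k')})$. Since $g_1$ is analytic and nonzero, this mass diverges. The number of particles in $[-1,1]$ is Poisson with this mean, so the finite systems have no local limit at time $1$. Thus Proposition~\ref{prop:data} and the existence of the limit cannot be extended to $\gamma=0$.
\end{remark}

\end{document}
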